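\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Gam}{\mathrm{Gamma}}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Classification of half-space stationary measures]{Classification and basins of attraction of stationary measures for the log-gamma polymer and KPZ equation in half-space}
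\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjectures of Barraquand and Corwin on the long-time behavior of the KPZ equation and the log-gamma polymer in a half-space. For every value of the boundary parameter, each stationary measure is a mixture of the measures that they constructed; no growth or ergodicity assumption is made. We also find the exact basins of attraction. The height increments converge in distribution if and only if a tilted mass of the initial data has a finite exponential growth rate, and this rate selects the limit. When the data is imposed in the distant past, the convergence is almost sure, throughout the phase diagram. Both models are treated by one general theorem about totally positive kernels.
\end{abstract}

\maketitle

\section{Introduction}

An interface growing on a half-line is influenced by its boundary and by its slope at infinity, and its long-time state is decided by a competition between the two. For the half-space KPZ equation and the half-space log-gamma polymer, Barraquand and Corwin \cite{BC} constructed a one-parameter family of stationary measures for each boundary parameter. Following predictions in \cite{BLD21,BLD22}, they conjectured that there are no other extremal stationary measures, and that initial data with an asymptotic slope is attracted to the member of the family given by a certain phase diagram. Das, Sorensen and Yang \cite{DSY} recently proved the analogous statements for geometric last passage percolation. To our knowledge, the conjectures have remained open for both of the models in which they were posed.

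This paper proves both conjectures. It also replaces the hypothesis of an asymptotic slope by a weaker condition, which is necessary as well as sufficient for convergence to equilibrium.

\subsection{Half-space KPZ equation}
Fix $u\in\R$ and a space-time white noise $\xi$ on $\R\times\R_{\ge0}$. We consider
\begin{equation}\label{eq:KPZ}\tag{KPZ$_u$}
\partial_t h=\tfrac12\partial_x^2h+\tfrac12(\partial_xh)^2+\xi,\qquad \partial_xh\big|_{x=0}=u,
\end{equation}
with the conventions of \cite{BC}: $e^h$ solves the multiplicative stochastic heat equation with Robin parameter $u-\frac12$. Let $Z(s,x;t,y)$, $s<t$, be the Green's function of that equation \cite[Proposition 5.3]{BC}.

\emph{Initial data} will mean a nonzero locally finite Borel measure $\nu$ on $\R_{\ge0}$. A height function $f$ is identified with $e^{f(x)}dx$, and the narrow wedge is $\delta_0$. The solution started from $\nu$ at time $s$, and its increment process, are
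\begin{equation}\label{eq:solution}
h^{\nu,s}(t,y)=\log\int\nu(dx)\,Z(s,x;t,y),\qquad \bar h^{\nu,s}(t,y)=h^{\nu,s}(t,y)-h^{\nu,s}(t,0).
\end{equation}
We call $\nu$ \emph{admissible} if the solution does not blow up, that is, if the integral is almost surely finite for each $t>s$ and $y$. By taking expectations, this holds whenever $\int e^{-ax^2}\nu(dx)<\infty$ for all $a>0$. A probability measure $\pi$ on continuous functions vanishing at $0$ is \emph{stationary} if $\pi$-almost every $f$ is admissible and, for $f\sim\pi$ independent of $\xi$, the process $\bar h^{f,0}(t,\cdot)$ has law $\pi$ for all $t>0$. Continuous functions carry the topology of locally uniform convergence.

\subsubsection{Stationary measures and their basins}
Throughout the paper, $v_c=\min\{0,u\}$, and a $\Gam(0)$ random variable equals $0$.

\begin{definition}
For $v\le v_c$, let $\pi_v$ be the law of
\begin{equation}\label{eq:Huv}
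\HH_{u,v}(x)=B_2(x)+\log\Big(1+\zeta\int_0^xe^{B_1(s)-B_2(s)}ds\Big),
\end{equation}
where $B_1,B_2$ are standard Brownian motions with drifts $-v$ and $v$, $\zeta\sim\Gam(u-v)$, and the three are independent.
\end{definition}

By \cite[Theorem 1.4]{BC}, each $\pi_v$ is stationary.

\begin{definition}
Initial data $\nu$ is \emph{regular} if the limit
\[
\kappa(\nu)=\lim_{x\to\infty}\frac1x\log\int_{[0,x]}e^{v_cy}\,\nu(dy)
\]
exists and is finite. In that case $\kappa(\nu)\ge0$, and we set $v(\nu)=v_c-\kappa(\nu)$.
\end{definition}

Our first result is the following.

\begin{theorem}\label{thm:KPZ}
Fix any $u\in\R$.
\begin{enumerate}
\item[(1)] \textbf{One force--one solution.} For each $v\le v_c$ there is a random function $b_v$ with law $\pi_v$, measurable with respect to the noise up to time $0$, with the following property. Almost surely, for every regular $\nu$ with $v(\nu)=v$,
\[
\bar h^{\nu,-T}(0,\cdot)\longrightarrow b_v\quad\text{locally uniformly as }T\to\infty.
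\]
\item[(2)] \textbf{Basins of attraction.} For admissible $\nu$, the process $\bar h^{\nu,0}(T,\cdot)$ converges in distribution as $T\to\infty$ if and only if $\nu$ is regular. The limit is then $\pi_{v(\nu)}$.
\item[(3)] \textbf{Classification.} The stationary measures are exactly the mixtures $\int\pi_v\,m(dv)$, where $m$ is a probability measure on $(-\infty,v_c]$, and $m$ is unique. In particular, the extremal stationary measures are exactly the $\pi_v$.
\end{enumerate}
\end{theorem}

If $f(x)/x\to-w$, then $f$ is regular and $v(f)=\min\{w,u,0\}$. Hence Theorem \ref{thm:KPZ} proves \cite[Conjecture 1.5]{BC}, including on the phase boundaries, and with no further condition on $f$. Random initial data independent of the noise is covered by conditioning. Regular data need not have a slope. For example, when $u\ge0$ the measure $\sum_ne^{n^2}\delta_{n^2}$ is attracted to $\pi_{-1}$, while the solution started from $\sum_ne^{2^n}\delta_{2^n}$ does not converge. The null set in part (1) may depend on $v$.

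Call the law of $(f_1,\dots,f_k)$ \emph{jointly stationary} if it is preserved when all the $f_i$ evolve under the same noise.

\begin{corollary}\label{cor:joint}
The jointly stationary laws are exactly the mixtures of the laws of $(b_{v_1},\dots,b_{v_k})$. In particular, there is exactly one jointly stationary law with marginals $\pi_{v_1},\dots,\pi_{v_k}$.
\end{corollary}

\begin{remark}
Let $u<0$, so that $b_u$ is a Brownian motion with negative drift $u$. For $\nu=\delta_0$, Lemma \ref{lem:critical} shows that the convergence in part (1) is monotone. It follows that the polymer endpoint density $Z(0,0;T,\cdot)/\int Z(0,0;T,y)dy$ converges in distribution, in $L^1(\R_{\ge0})$, to $e^{b_u}/\int e^{b_u}$. This is the pinning picture predicted in \cite{BLD21}.
\end{remark}

\subsubsection{Relation to previous work}
The conjectured phase diagram is the analogue of Liggett's ergodic theorem for half-line ASEP \cite{Lig}. On the full line, a one force--one solution principle for the KPZ equation was proved in \cite{JRS}; see also \cite{DuS}, and \cite{BL} for a model with kick forcing. For the equation on a bounded interval, see \cite{Par}.

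The closest earlier work is \cite{DSY}, on half-space geometric last passage percolation. There, the stationary and jointly stationary measures are classified, and a one force--one solution principle is proved for data that has a slope, or whose upper slope is at most a critical value. In the second regime the principle is stated in probability, and its proof uses exact formulas and Gibbsian line ensembles. The authors name the half-space KPZ equation as a subject for future work. Explicit jointly stationary measures for both of our models were constructed by Dauvergne and Zhang \cite{DZ}, and Corollary \ref{cor:joint} is the corresponding uniqueness statement. We have not seen a necessary and sufficient condition like that of Theorem \ref{thm:KPZ}(2) in this literature.

\subsubsection{Ideas in the proof of Theorem \ref{thm:KPZ}}
The outer scheme is a known one. We locate the starting point of the polymer on the linear scale, and use path crossing to trap a general solution between two stationary ones \cite{GRSY,JRS,DSY}. As in \cite{DSY}, there is no stationary lower bound when $v=v_c$, and the narrow wedge takes its place. Three further ideas let us carry this out with no exact formulas beyond \eqref{eq:Huv}.

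First, It\^o's formula, applied far from the boundary, gives the growth rates of the stationary solutions. Convex duality turns these into estimates on $Z$, in the spirit of \cite{Sep}. The estimates hold pointwise because, after time reversal, the Green's function divided by a stationary solution is monotone.

Second, the increments of the narrow wedge solution increase in time to a limit lying below the stationary solution with law $\pi_{v_c}$. Any gap between the two would cost the narrow wedge a positive amount of growth per unit time. Since their growth rates agree, there is no gap.

Third, if $\nu$ is not regular, then record points of its tilted mass produce long windows of time on which the solution either has different slopes near the boundary or has arbitrarily large ones. So even the time averages of its law fail to converge to a probability measure. This gives necessity in part (2). By Birkhoff's theorem it also shows that every stationary measure is carried by regular functions, which gives part (3).

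\subsection{Half-space log-gamma polymer}
Fix $\alpha>0$ and $u>-\alpha$. Let $(\varpi_{n,m})_{n\ge m}$, $n,m\in\Z$, be independent, with $\varpi_{n,m}\sim\Gam^{-1}(2\alpha)$ for $n>m$ and $\varpi_{n,n}\sim\Gam^{-1}(\alpha+u)$. The partition function solves
\begin{equation}\label{eq:dSHE}
z(n,m)=\varpi_{n,m}\big(z(n-1,m)+z(n,m-1)\big)\ \text{ for }n>m,\qquad z(n,n)=\varpi_{n,n}\,z(n,n-1).
\end{equation}
Initial data is a nonzero measure $\nu$ on $\Z_{\ge1}$ with finite atoms, and is always admissible. Starting at time $s$ means setting $z(s+x,s)=\nu(\{x\})$, and we write $h^{\nu,s}(t,y)=\log z(t+y,t)$ for $y\in\Z_{\ge0}$. Increments and stationary measures are defined as before.

\subsubsection{Stationary measures and their basins}
For $v\in(-\alpha,v_c]$, let $\pi_v$ now denote the law of $\log z_{u,v}$, where
\begin{equation}\label{eq:zuv}
z_{u,v}(k)=r_2(k)+\zeta\sum_{\ell=1}^k r_1(\ell)\frac{r_2(k)}{r_2(\ell-1)}.
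\end{equation}
Here $r_1,r_2$ are multiplicative random walks started from $1$, with $\Gam^{-1}(\alpha+v)$ and $\Gam^{-1}(\alpha-v)$ steps respectively, $\zeta\sim\Gam(u-v)$, and the three are independent. These laws are stationary by \cite[Theorem 1.8]{BC}. Let $\psi$ be the digamma function. We call $\nu$ \emph{regular} if
\[
\kappa(\nu)=\lim_{x\to\infty}\frac1x\log\sum_{k=1}^xe^{\psi(\alpha+v_c)k}\,\nu(\{k\})
\]
exists and is finite, and we then define $v(\nu)\in(-\alpha,v_c]$ by $\psi(\alpha+v(\nu))=\psi(\alpha+v_c)-\kappa(\nu)$.

\begin{theorem}\label{thm:LG}
For all $\alpha>0$ and $u>-\alpha$, the three parts of Theorem \ref{thm:KPZ} and Corollary \ref{cor:joint} hold for the half-space log-gamma polymer, with $T\in\Z$ and $v\in(-\alpha,v_c]$.
\end{theorem}

If $\frac1k\log z(k,0)\to-\psi(\alpha+w)$, then $v(\nu)=\min\{w,u,0\}$. Thus Theorem \ref{thm:LG} proves \cite[Conjecture 1.9]{BC}.

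\subsubsection{Relation to previous work}
For the point-to-point partition function, convergence of the increments along the antidiagonal was proved by Das and Zhu \cite{DaZ} for $u<0$ and by Das and Serio \cite{DaS} for $u>0$, using line ensembles. Theorem \ref{thm:LG} concerns horizontal increments, as the conjecture does. It covers all initial data and all $u$, including $u=0$.

\subsubsection*{Outline}
Section \ref{sec:general} states and proves a general result, Theorem \ref{thm:general}. Its hypotheses are checked for the log-gamma polymer in Section \ref{sec:LG} and for the KPZ equation in Section \ref{sec:KPZ}.

\section{Long-time behavior of half-space polymer kernels}\label{sec:general}

\subsection{Notation and definitions}
We work in two settings at once. In the \emph{continuous} setting, time is real, $\XX=\R_{\ge0}$, $dx$ is Lebesgue measure and $x_0=0$. In the \emph{discrete} setting, time is integer, $\XX=\Z_{\ge0}$, $dx$ is counting measure and $x_0=1$. Starting points, initial data and all spatial integrals live on $\XX\cap[x_0,\infty)$.

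We are given a random environment that is stationary in time and independent over disjoint time intervals. We are also given a nonnegative, jointly continuous kernel $Z(s,x;t,y)$, for $s<t$, $x\ge x_0$ and $y\in\XX$. It depends only on the environment in $(s,t]$ and is covariant under time shifts. Solutions, admissibility and stationarity are defined through \eqref{eq:solution}. We abbreviate
\[
G_T(x)=Z(-T,x;0,0),\qquad Z_T^\nu(y)=\int\nu(dx)Z(-T,x;0,y),\qquad F_\nu(x)=\log\nu([x_0,x]).
\]
We write $o(|t|+x)$ for a random function that is almost surely bounded in absolute value by $K_\eps+\eps(|t|+x)$ for every $\eps>0$. Here $K_\eps<\infty$ is random but does not depend on $(t,x)$.

Our first assumption concerns the kernel.
\begin{enumerate}
\item[(A1)] For fixed $s<r<t$, almost surely, for all $x,y$,
\[
Z(s,x;t,y)=\int Z(s,x;r,w)Z(r,w;t,y)\,dw,
\]
and for all $x\le x'$ and $y\le y'$,
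\begin{equation}\label{eq:TP}
Z(s,x;t,y)Z(s,x';t,y')\ge Z(s,x;t,y')Z(s,x';t,y).
\end{equation}
Moreover $Z(s,x;t,y)>0$ for all $x,y$ in the continuous setting, and exactly when $x\le y+t-s$ in the discrete setting.
\end{enumerate}

Given a stationary measure $\pi$, start a solution at time $-n$ from a sample of $\pi$ independent of the environment. The joint laws of the environment and the increments of these solutions are consistent in $n$. Kolmogorov's extension theorem therefore gives, on an enlarged probability space, the \emph{eternal solution} with law $\pi$. This is a process $h(t,x)$, defined at all times, with $h(0,0)=0$, $\bar h(t,\cdot)\sim\pi$, and
\[
e^{h(t,y)}=\int e^{h(s,x)}Z(s,x;t,y)\,dx\qquad\text{for }s<t.
\]
Its increments and the environment are jointly stationary under time shifts.

\begin{enumerate}
\item[(A2)] There is a weakly continuous family $(\Pi_\kappa)_{\kappa\ge0}$ of stationary measures such that $f(1)\to\infty$ in probability under $\Pi_\kappa$ as $\kappa\to\infty$. There are a strictly convex $C^1$ function $\lambda:\R_{\ge0}\to\R_{\ge0}$ with $\lambda(0)=0$, and a constant $\sigma\le0$, such that the eternal solutions $h_\kappa$ satisfy
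\[
h_\kappa(t,x)=\lambda(\kappa)t+\kappa x+o(|t|+x)\ \text{ for }\kappa>0,\qquad h_0(t,x)=\sigma x+o(|t|+x).
\]
\item[(A3)] For $T\ge1$ and $x_0\le x\le x'$, we have $G_T(x')\le e^{o(T+x')}\min\{1,G_T(x)\}$.
\end{enumerate}

In the continuous setting, the composition laws above hold simultaneously for all rational times. Whenever we use one of them at time $-T$, we deduce from it a non-strict inequality whose two sides are continuous in $T$. The inequality then holds for real $T$ as well, and we will not repeat this remark.

\subsection{The general theorem}
In this section, $\nu$ is called \emph{regular} if $F_\nu(x)/x$ has a finite limit $\kappa(\nu)$. This limit is necessarily nonnegative.

\begin{theorem}\label{thm:general}
Assume \textup{(A1)--(A3)}.
\begin{enumerate}
\item[(1)] Fix $\kappa\ge0$. Almost surely, for every regular $\nu$ with $\kappa(\nu)=\kappa$, we have $\bar h^{\nu,-T}(0,\cdot)\to h_\kappa(0,\cdot)$ locally uniformly. In particular $h_\kappa(0,\cdot)$ is a function of the environment up to time $0$.
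\item[(2)] For admissible $\nu$, $\bar h^{\nu,0}(T,\cdot)$ converges in distribution if and only if $\nu$ is regular. The limit is then $\Pi_{\kappa(\nu)}$.
\item[(3)] The stationary measures are exactly the mixtures of the $\Pi_\kappa$, and the mixing measure is unique. The jointly stationary laws are exactly the mixtures of the laws of $(h_{\kappa_1}(0,\cdot),\dots,h_{\kappa_k}(0,\cdot))$.
\end{enumerate}
\end{theorem}

Our two models satisfy (A2) and (A3) only after a change of normalization. For constants $\lambda_c,\theta_c$, put
\begin{equation}\label{eq:gauge}
\hat Z(s,x;t,y)=e^{-\lambda_c(t-s)+\theta_c(x-y)}Z(s,x;t,y).
\end{equation}
This preserves (A1). It replaces a solution $h(t,x)$ by $h(t,x)-\lambda_ct-\theta_cx$ up to a constant, and initial data $\nu$ by $e^{-\theta_cx}\nu(dx)$.

\subsection{Locating the starting point of the polymer}
Write $a_\kappa=\lambda'(\kappa)$. This is continuous and strictly increasing, with $a_0\ge0$; let $a_\infty$ be its supremum. Put $N(y)=Z(-1,x_0;0,y)>0$. Decomposing at time $-1$ and using \eqref{eq:TP}, we see that for $T>1$ and every $\nu$,
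\begin{equation}\label{eq:mono}
y\mapsto Z^\nu_T(y)/N(y)\quad\text{is nondecreasing.}
\end{equation}
For $\kappa>0$, let $\nu^\kappa_T(dx)=e^{h_\kappa(-T,x)}dx$. By (A2),
\begin{equation}\label{eq:nuT}
Z_T^{\nu_T^\kappa}(y)=e^{h_\kappa(0,y)},\qquad F_{\nu_T^\kappa}(x)=-\lambda(\kappa)T+\kappa x+o(T+x)\ \text{ for }x\ge x_0+1.
\end{equation}

\begin{lemma}\label{lem:upper}
Fix $\kappa>0$ and $y\in\XX$. For $T\ge2$ and $x\ge x_0$,
\[
\log Z(-T,x;0,y)\le\lambda(\kappa)T-\kappa x+o(T+x).
\]
\end{lemma}

\begin{proof}
Let $y=0$ first. For $x<x_0+1$ the claim follows from (A3) and $\lambda\ge0$. For $x\ge x_0+1$, (A2) and (A3) give
\[
1=e^{h_\kappa(0,0)}\ge\int_{(x-1,x]}e^{h_\kappa(-T,w)}G_T(w)\,dw\ge G_T(x)\,e^{-\lambda(\kappa)T+\kappa x+o(T+x)}.
\]
For $y>0$, take an integer $k>y$. By (A1) and \eqref{eq:mono},
\[
Z(-T,x;k,0)\ge Z(-T,x;0,y)\int_{[y,y+1)}\frac{N(w)}{N(y)}Z(0,w;k,0)\,dw.
\]
The integral is positive and does not depend on $(T,x)$. Now bound the left side by the case $y=0$, applied to the environment shifted by $k$.
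\end{proof}

Given $\kappa\ge0$ and $\delta>0$, define
\[
D_T=\{x:|x-a_\kappa T|\ge\delta T\}\ \text{ if }\kappa>0,\qquad D_T=\{x:x\ge(a_0+\delta)T\}\ \text{ if }\kappa=0.
\]
For $\eps>0$, $C\in\R$ and $r\le\infty$, we will use the following two conditions on $\nu$:
\begin{align}
F_\nu(x)&\le C+\kappa x+\eps(T+x)\quad\text{for all }x\le r,\label{eq:a}\\
F_\nu(x_*)&\ge C+\kappa x_*-\eps T\quad\text{for some $x_*$ with }|x_*-a_\kappa T|\le\eps T.\label{eq:b}
\end{align}

\begin{lemma}\label{lem:tails}
Fix $\kappa\ge0$ and $\delta>0$. There are constants $\eps,c>0$ with the following property. For each $y$, almost surely, for all large $T$ and all $(\nu,C,r)$ satisfying \eqref{eq:a},
\[
\int_{D_T\cap[x_0,r]}\nu(dx)Z(-T,x;0,y)\le e^{C+(\lambda(\kappa)-2c)T}.
\]
\end{lemma}

\begin{proof}
Choose $\eta>0$, with $\eta<\kappa$ if $\kappa>0$, so small that
\[
\lambda(\kappa\pm\eta)\le\lambda(\kappa)\pm\eta a_\kappa+\eta\delta/2.
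\]
When $\kappa=0$ only the plus sign is needed. Choose $\eps$ with $2\eps(1+a_\kappa+\delta)\le\eta\delta/4$.

Consider an interval $[j,j+1)$, $j\in\Z_{\ge0}$, that meets $D_T$, and put $d=|j-a_\kappa T|\ge\delta T-1$. Bound the mass of $[j,j+1)\cap[x_0,r]$ by \eqref{eq:a}. Bound $Z$ by Lemma \ref{lem:upper} with parameter $\kappa\pm\eta$, taking the sign of $j-a_\kappa T$. For large $T$, uniformly in $j$, the contribution of this interval is at most
\[
\exp\big(C+\lambda(\kappa)T+\eta\delta T/2-\eta d+2\eps(T+j)\big).
\]
Since $T+j\le(1+a_\kappa)T+d$, the sum over $j$ is at most a constant times $e^{C+(\lambda(\kappa)-\eta\delta/4)T}$. Take $c=\eta\delta/10$.
\end{proof}

\begin{lemma}\label{lem:lower}
Fix $\kappa\ge0$ and $c>0$. There is a constant $\eps>0$ such that, almost surely, for all large $T$,
\[
G_T(x)\ge e^{(\lambda(\kappa)-\kappa a_\kappa-c)T}\qquad\text{for }x_0\le x\le(a_\kappa+\eps)T.
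\]
\end{lemma}

\begin{proof}
Take $\kappa'>\kappa$ and $\delta=(a_{\kappa'}-a_\kappa)/2$. By \eqref{eq:nuT}, Lemma \ref{lem:tails} applies to $\nu_T^{\kappa'}$, with parameters $(\kappa',\delta)$, $C=-\lambda(\kappa')T$ and $r=\infty$. So for large $T$, at least half of the integral $\int\nu_T^{\kappa'}(dx)G_T(x)=1$ comes from $|x-a_{\kappa'}T|<\delta T$. By \eqref{eq:nuT} again, some $x'$ in this range satisfies
\[
\log G_T(x')\ge\big(\lambda(\kappa')-\kappa'(a_{\kappa'}+\delta)\big)T+o(T).
\]
By (A3), the same bound holds for all $x\le(a_{\kappa'}-\delta)T=(a_\kappa+\delta)T$. The coefficient of $T$ tends to $\lambda(\kappa)-\kappa a_\kappa$ as $\kappa'\downarrow\kappa$. Take $\kappa'$ close to $\kappa$, and $\eps=\delta$.
\end{proof}

\begin{proposition}\label{prop:local}
Fix $\kappa\ge0$ and $\delta>0$. There are constants $\eps=\eps(\kappa,\delta)\in(0,\delta)$ and $c>0$ with the following property. For each $y$, almost surely, for all large $T$ and all $(\nu,C,r)$ satisfying \eqref{eq:a} and \eqref{eq:b},
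\[
\int_{D_T\cap[x_0,r]}\nu(dx)Z(-T,x;0,y)\le e^{-cT}Z^\nu_T(0).
\]
\end{proposition}

\begin{proof}
Take $c$ from Lemma \ref{lem:tails}, and apply Lemma \ref{lem:lower} with $c/2$. If $\eps$ is small enough, then \eqref{eq:b} gives
\[
Z_T^\nu(0)\ge e^{F_\nu(x_*)}\inf_{x\le x_*}G_T(x)\ge e^{C+(\lambda(\kappa)-c)T}.
\]
Combine this with Lemma \ref{lem:tails}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:general}}
Fix $y\in\XX$ with $y>0$, and define
\[
\RR_T(\nu)=\frac{Z_T^\nu(y)}{Z_T^\nu(0)},\qquad R_T(x)=\frac{Z(-T,x;0,y)}{G_T(x)}.
\]
In the discrete setting, $R_T(x)$ means $R_T(\lceil x\rceil)$. By Lemma \ref{lem:lower}, $R_T(aT)$ is well defined for $0<a<a_\infty$ and large $T$. Let $\underline R(a)$ and $\overline R(a)$ be its lower and upper limits as $T\to\infty$. They depend only on the environment. By \eqref{eq:TP}, the functions $R_T$, $\underline R$ and $\overline R$ are nondecreasing. Moreover, whenever $0<Z_T^\nu(0)<\infty$,
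\begin{gather}
\RR_T(\nu)\ge R_T(x_0),\label{eq:min}\\
R_T(aT)\Big(1-\frac{\int_{x<aT}\nu(dx)G_T(x)}{Z_T^\nu(0)}\Big)\le\RR_T(\nu)\le R_T(aT)+\frac{\int_{x>aT}\nu(dx)Z(-T,x;0,y)}{Z_T^\nu(0)}.\label{eq:sandwich}
\end{gather}
Finally, let $g(r)=r/(1+r)$, with $g(\infty)=1$, and put $\gamma_y(\kappa)=\EE\,g(e^{h_\kappa(0,y)})$. By (A2), $\gamma_y$ is continuous and $\gamma_1(\kappa)\to1$ as $\kappa\to\infty$.

\medskip
\noindent\textbf{Part (1).}
Let $\kappa>0$. By \eqref{eq:nuT}, Proposition \ref{prop:local} applies to $\nu_T^\kappa$ with $C=-\lambda(\kappa)T$, $r=\infty$ and $x_*=a_\kappa T$. Hence \eqref{eq:sandwich} gives, almost surely,
\begin{equation}\label{eq:compare}
\overline R(a)\le e^{h_\kappa(0,y)}\le\underline R(a')\qquad\text{for }0<a<a_\kappa<a'<a_\infty.
\end{equation}
The next lemma replaces this for $\kappa=0$.

\begin{lemma}\label{lem:critical}
Almost surely, $R_T(x_0)$ increases to $e^{h_0(0,y)}$ as $T\to\infty$.
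\end{lemma}

\begin{proof}
For $T'>T$, both $Z(-T',x_0;0,\cdot)$ and $e^{h_0(0,\cdot)}$ have the form $Z_T^\nu$. So \eqref{eq:min} shows that $R_T(x_0)$ is nondecreasing in $T$ and at most $e^{h_0(0,y)}$. The same reasoning applies at every integer time $j$ and every $w\in\XX$. Thus
\[
U_j(w)=\lim_{n\to\infty}\frac{Z(-n,x_0;j,w)}{Z(-n,x_0;j,0)}
\]
exists as an increasing limit, and $0<U_j(w)\le e^{\bar h_0(j,w)}$.

Fix an integer $k\ge1$ and define $\Delta_j$ by
\[
\int U_j(w)Z(j,w;j+k,0)\,dw=\exp\big(h_0(j+k,0)-h_0(j,0)-\Delta_j\big).
\]
Replacing $U_j$ by $e^{\bar h_0(j,\cdot)}$ would give $\Delta_j=0$. Hence $(\Delta_j)_{j\in\Z}$ is a nonnegative stationary sequence. By the composition law, for $j>-n$,
\[
\frac{Z(-n,x_0;j+k,0)}{Z(-n,x_0;j,0)}\le\exp\big(h_0(j+k,0)-h_0(j,0)-\Delta_j\big).
\]
Take $n=mk+1$ and multiply these inequalities over $j=-k,-2k,\dots,-mk$. This gives
\[
\sum_{i=1}^m\Delta_{-ik}\le-h_0(-mk,0)-\log G_n(x_0)+\log Z(-n,x_0;-n+1,0).
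\]
The first term on the right is $o(m)$ by (A2). The second is at most $o(m)$ by Lemma \ref{lem:lower} with $\kappa=0$. The law of the third does not depend on $m$. Therefore $\frac1m\sum_{i=1}^m\Delta_{-ik}\to0$ in probability, and
\[
\EE\min\{1,\Delta_0\}\le\EE\min\Big\{1,\frac1m\sum_{i=1}^m\Delta_{-ik}\Big\}\longrightarrow0.
\]
So $\Delta_0=0$ almost surely. This means that $U_0(w)=e^{h_0(0,w)}$ for almost every $w$ with $Z(0,w;k,0)>0$. Since $k$ is arbitrary, the discrete case is proved. In the continuous case, $U_0/N$ is nondecreasing by \eqref{eq:mono} and agrees almost everywhere with a continuous function. Hence the two agree at every $w>0$.
\end{proof}

For $\kappa\ge0$ put $R_\kappa^+=\inf_{a>a_\kappa}\overline R(a)$. Put $R_\kappa^-=\sup_{a<a_\kappa}\underline R(a)$ for $\kappa>0$, and $R_0^-=\lim_TR_T(x_0)$. By \eqref{eq:compare}, Lemma \ref{lem:critical} and the monotonicity of $R_T$,
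\[
R_\kappa^-\le e^{h_\kappa(0,y)}\le R_\kappa^+,
\]
with equality on the left when $\kappa=0$. Also by \eqref{eq:compare}, $\EE g(R_\kappa^+)\le\gamma_y(\kappa')$ for $\kappa'>\kappa$, and $\EE g(R_\kappa^-)\ge\gamma_y(\kappa')$ for $0<\kappa'<\kappa$. Let $\kappa'\to\kappa$. Since $\gamma_y$ is continuous and $g$ is strictly increasing,
\begin{equation}\label{eq:equal}
R_\kappa^-=e^{h_\kappa(0,y)}=R_\kappa^+\quad\text{almost surely.}
\end{equation}

Now let $\nu$ be regular with $\kappa(\nu)=\kappa$. For any $\eps>0$ and all large $T$, it satisfies \eqref{eq:a} and \eqref{eq:b} with $C=0$, $r=\infty$ and $x_*=(a_\kappa+\eps)T$. By Lemmas \ref{lem:tails} and \ref{lem:lower}, $0<Z_T^\nu(0)<\infty$ for large $T$. Apply Proposition \ref{prop:local} along a sequence $\delta\downarrow0$, together with \eqref{eq:sandwich}, and use \eqref{eq:min} for the lower bound when $\kappa=0$. We obtain
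\[
R_\kappa^-\le\liminf_T\RR_T(\nu)\le\limsup_T\RR_T(\nu)\le R_\kappa^+,
\]
outside a null set that does not depend on $\nu$. By \eqref{eq:equal}, $\bar h^{\nu,-T}(0,y)\to h_\kappa(0,y)$ for all rational $y\in\XX$. In view of \eqref{eq:mono}, this is convergence of monotone functions to a continuous limit on a dense set. It is therefore locally uniform.

\medskip
\noindent\textbf{Part (2).}
The processes $\bar h^{\nu,0}(T,\cdot)$ and $\bar h^{\nu,-T}(0,\cdot)$ have the same law, so sufficiency follows from part (1). Necessity follows from the next, stronger statement.

\begin{proposition}\label{prop:cesaro}
Let $\nu$ be admissible. Suppose that for every integer $y\ge1$, the Ces\`aro means of the sequence $\EE g(\RR_n(\nu))$ converge to a limit $L_y<1$. Then $\nu$ is regular.
\end{proposition}

\begin{proof}
Write $F=F_\nu$, and let $0\le\underline\kappa\le\overline\kappa\le\infty$ be the lower and upper limits of $F(x)/x$. We may assume $\overline\kappa>0$. The function $F$ is upper semicontinuous, so $F(x)-\kappa x$ attains its maximum on compact intervals.

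We will use windows of time of the form
\begin{equation}\label{eq:window}
I_j=\{n\in\Z_{\ge1}:|x_j-a_\kappa n|\le\eps n\},\qquad\text{where }x_j\to\infty\text{ and }0<\eps<a_\kappa.
\end{equation}
These are the integer points of intervals whose endpoints have a fixed ratio. By the hypothesis, the average of $\EE g(\RR_n(\nu))$ over $I_j$ therefore tends to $L_y$.

\emph{Step 1: $L_y\ge\gamma_y(\kappa')$ for all $0<\kappa'<\overline\kappa$.}
Choose $\kappa\in(\kappa',\overline\kappa)$, $\delta<a_\kappa-a_{\kappa'}$ and $\eps=\eps(\kappa,\delta)$. Let $x_j$ maximize $F(x)-\kappa x$ over $[x_0,j]$, and let $C_j$ be the maximum. Since $\kappa<\overline\kappa$, both $C_j$ and $x_j$ tend to infinity. For $T=n\in I_j$, conditions \eqref{eq:a} and \eqref{eq:b} hold with $C=C_j$ and $r=x_*=x_j$. Also $(a_\kappa-\delta)n\le r$. By Proposition \ref{prop:local}, \eqref{eq:sandwich} and \eqref{eq:compare},
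\[
\liminf_{j\to\infty}\min_{n\in I_j}\RR_n(\nu)\ge\underline R(a_\kappa-\delta)\ge e^{h_{\kappa'}(0,y)}.
\]
The claim follows by Fatou's lemma. Since $L_1<1$ and $\gamma_1(\kappa')\to1$ as $\kappa'\to\infty$, we conclude that $\overline\kappa<\infty$.

\emph{Step 2: if $\underline\kappa<\overline\kappa$, then there is $\kappa_2\in(0,\overline\kappa)$ with $L_y\le\gamma_y(\kappa_2)$ for all $y$.}
Choose $\kappa_1\in(\underline\kappa,\overline\kappa)$, then $q>1$ with $q\kappa_1<\overline\kappa$, and $r_j\to\infty$ with $F(r_j)\le\kappa_1r_j$. Write $\bar a=a_{\overline\kappa}>0$. Choose $\delta_0>0$ with $\bar a+\delta_0<q(\bar a-\delta_0)$, and let $\eps_0=\eps(\overline\kappa,\delta_0)$. Next choose $\kappa\in(q\kappa_1,\overline\kappa)$ so close to $\overline\kappa$ that
\[
\bar a-a_\kappa\le\eps_0/2,\qquad(\overline\kappa-\kappa)(\bar a+\eps_0)\le\eps_0.
\]
Finally choose $\delta<\bar a-a_\kappa$ and $\kappa_2$ with $a_\kappa+\delta<a_{\kappa_2}<\bar a$, and put $\eps=\min\{\eps(\kappa,\delta),\eps_0/2\}$. None of these choices depends on $y$.

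Let $x_j$ maximize $F(x)-\kappa x$ over $[x_0,r_j]$, with maximum $C_j$. Again $C_j,x_j\to\infty$. For $x\in[r_j/q,r_j]$ we have $F(x)\le\kappa_1r_j\le q\kappa_1x<\kappa x$. Hence $x_j<r_j/q$ once $C_j>0$.

Let $j$ be large and $n\in I_j$, with $I_j$ as in \eqref{eq:window}. Then
\[
|x_j-\bar an|\le\eps_0n,\qquad F(x_j)\ge\kappa x_j\ge\overline\kappa x_j-\eps_0n,\qquad F(x)\le\overline\kappa x+\eps_0(n+x)\ \text{ for all }x.
\]
So Proposition \ref{prop:local} applies with parameters $(\overline\kappa,\delta_0)$, $C=0$ and $r=\infty$, and controls the region $x\ge(\bar a+\delta_0)n$. It also applies with parameters $(\kappa,\delta)$, $C=C_j$ and $r=r_j$, and controls the region $(a_\kappa+\delta)n\le x\le r_j$. The two regions overlap, because
\[
r_j>qx_j\ge q(\bar a-\delta_0)n>(\bar a+\delta_0)n.
\]
By \eqref{eq:sandwich} and \eqref{eq:compare},
\[
\limsup_{j\to\infty}\max_{n\in I_j}\RR_n(\nu)\le\overline R(a_\kappa+\delta)\le e^{h_{\kappa_2}(0,y)}.
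\]
The claim follows since $g$ is bounded.

\emph{Conclusion.}
Suppose that $\underline\kappa<\overline\kappa$, and take $\kappa_3\in(\kappa_2,\overline\kappa)$. The two steps give $\gamma_y(\kappa_3)\le\gamma_y(\kappa_2)$ for all integers $y\ge1$. But $h_{\kappa_2}(0,y)\le h_{\kappa_3}(0,y)$ by \eqref{eq:compare}. So these two functions agree almost surely at all integers. This is impossible, since by (A2) their slopes are $\kappa_2$ and $\kappa_3$.
\end{proof}

\medskip
\noindent\textbf{Part (3).}
Let $\pi$ be stationary, and let $f\sim\pi$ be independent of the environment. Then $(\bar h^{f,0}(n,\cdot))_{n\ge1}$ is a stationary Markov chain. By Birkhoff's theorem, the Ces\`aro means of $g(\exp\bar h^{f,0}(n,y))$ converge almost surely. The limit is a conditional expectation of a random variable that is less than $1$, so it is less than $1$. Taking conditional expectations given $f$, we see that $\pi$-almost every $f$ satisfies the hypothesis of Proposition \ref{prop:cesaro}. Hence $\pi$-almost every $f$ is regular. Letting $T\to\infty$ in the definition of stationarity and using part (2), we obtain
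\[
\pi=\int\Pi_{\kappa(f)}\,\pi(df).
\]
Conversely, mixtures of the $\Pi_\kappa$ are stationary. By (A2), $\kappa(f)=\kappa$ for $\Pi_\kappa$-almost every $f$. So the mixing measure must be the law of $\kappa(f)$.

If $(f_1,\dots,f_k)$ is jointly stationary, then each $f_i$ is almost surely regular. Start this vector at time $-T$, condition on it, and apply part (1). This writes its law as a mixture of the laws of $(h_{\kappa_i}(0,\cdot))_{i\le k}$. Each of these laws is jointly stationary. Indeed, the $h_{\kappa_i}$ solve the same equation, and $\bar h_{\kappa_i}(t,\cdot)$ is a shift-covariant function of the environment up to time $t$. \qed

\section{Proof of Theorem \ref{thm:LG}}\label{sec:LG}

\subsection{The kernel}
For $x\ge1$, let $Z(s,x;t,y)$ be the sum of $\prod_{(i,j)\in\Gamma}\varpi_{i,j}$ over up-right paths $\Gamma$ in $\{i\ge j\}$ from $(s+x,s+1)$ to $(t+y,t)$. Iterating \eqref{eq:dSHE} shows that solutions are given by \eqref{eq:solution}. The composition law and the positivity statement in (A1) are immediate. Two paths whose starting points and endpoints are in opposite orders share a vertex, and exchanging their tails at the first such vertex is injective and preserves the product of the weights. This proves \eqref{eq:TP}.

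\subsection{Growth of the stationary solutions}
Put $\Lambda_v=-\psi(\alpha+v)-\psi(\alpha-v)$. Put $\sigma_v=-\psi(\alpha+v)$ for $v<v_c$, and $\sigma_{v_c}=-\psi(\alpha-v_c)$.

\begin{lemma}\label{lem:LGgrowth}
The eternal solution with law $\pi_v$ satisfies $h(t,x)=\Lambda_vt+\sigma_vx+o(|t|+x)$.
\end{lemma}

\begin{proof}
The walks $\log r_1$ and $\log r_2$ have drifts $-\psi(\alpha+v)\ge-\psi(\alpha-v)$. Let $\beta(k)$ be the maximum up to time $k$ of the sum of the absolute values of the two centered walks. If $v=u$, then $\zeta=0$ and $|\log z_{u,v}(k)-\sigma_vk|\le\beta(k)$. Otherwise $\sigma_v=-\psi(\alpha+v)$, and \eqref{eq:zuv} gives
\[
|\log z_{u,v}(k)-\sigma_vk|\le2\beta(k)+C\big(1+|\log\zeta|+\log(1+k)\big).
\]
The supremum of a random walk with negative drift and finite variance is integrable. So for each $\eps>0$, the identically distributed variables
\[
S_t=\sup_x\big(|\bar h(t,x)-\sigma_vx|-\eps x\big)
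\]
are integrable. By Borel--Cantelli, $S_t=o(|t|)$. Hence $\bar h(t,x)=\sigma_vx+o(|t|+x)$.

Next, $h(t+1,0)-h(t,0)=\log\varpi_{t+1,t+1}+\bar h(t,1)$ is stationary and integrable. We have $z_{u,v}(1)=r_2(1)r_1(1)\big(r_1(1)^{-1}+\zeta\big)$, and $r_1(1)^{-1}+\zeta\sim\Gam(\alpha+u)$. So the mean of this increment is
\[
-\psi(\alpha+u)-\psi(\alpha-v)-\psi(\alpha+v)+\psi(\alpha+u)=\Lambda_v.
\]
By Birkhoff's theorem, $h(t,0)/t$ has the same limit as $t\to\infty$ and as $t\to-\infty$, and this limit has mean $\Lambda_v$. For $t>0$, $e^{h(t,0)}$ is a polynomial with nonnegative coefficients in independent variables: the weights, $\zeta$, and the steps of $r_1$ and $r_2$. It has degree at most one in each. Changing finitely many of them changes $h(t,0)$ by an amount bounded uniformly in $t$. So the limit is constant, by Kolmogorov's zero--one law.
\end{proof}

\subsection{Matching with Section \ref{sec:general}}
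Apply \eqref{eq:gauge} with $\lambda_c=\Lambda_{v_c}$ and $\theta_c=-\psi(\alpha+v_c)$, and reparametrize by
\[
\kappa=\psi(\alpha+v_c)-\psi(\alpha+v),\qquad\lambda(\kappa)=\Lambda_v-\Lambda_{v_c}.
\]
The map $v\mapsto\kappa$ is a decreasing bijection from $(-\alpha,v_c]$ onto $[0,\infty)$, and the two notions of regularity coincide. Since $\psi'$ is positive and strictly decreasing,
\[
\lambda'(\kappa)=1-\frac{\psi'(\alpha-v)}{\psi'(\alpha+v)}
\]
is nonnegative and strictly increasing in $\kappa$. Also $\sigma=\sigma_{v_c}-\theta_c\le0$. Weak continuity of $\pi_v$ is clear from \eqref{eq:zuv}. As $v\downarrow-\alpha$, we have $r_1(1)\to\infty$ in probability, while $\zeta$ and $r_2(1)$ have positive limits in law. So $z_{u,v}(1)\to\infty$ in probability. Together with Lemma \ref{lem:LGgrowth}, this gives (A2).

It remains to check (A3). The reflection $(i,j)\mapsto(1-j,1-i)$ preserves the half-space and the law of the weights. Let $P_k(n,m)$ be the partition function from $(k,1)$ to $(n,m)$ in the reflected weights. Before normalization, $G_T(x)=P_1(T,T+1-x)$ for $1\le x\le T$, and $G_T(x)=0$ for $x>T$.

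Take an independent copy of $z_{u,v_c}$, and let $\tilde z(n,m)=\sum_{k\ge1}z_{u,v_c}(k)P_k(n,m)$. This is a stationary solution in the reflected weights. Exchanging tails as above gives
\[
P_1(T,m)P_k(T,m')\le P_1(T,m')P_k(T,m)\qquad\text{for }m\le m'.
\]
Hence $x\mapsto G_T(x)/\tilde z(T,T+1-x)$ is nonincreasing on $[1,T]$. It is also at most $1/z_{u,v_c}(1)$. By Lemma \ref{lem:LGgrowth}, uniformly in $1\le x\le T$,
\[
\log\tilde z(T,T+1-x)=\Lambda_{v_c}(T-x)+\sigma_{v_c}x+o(T)=\lambda_cT-\theta_cx+o(T).
\]
The normalized function $e^{-\lambda_cT+\theta_cx}G_T(x)$ is therefore $e^{o(T)}$ times a bounded nonincreasing function of $x$. This is (A3), and Theorem \ref{thm:LG} follows from Theorem \ref{thm:general}. \qed

\section{Proof of Theorem \ref{thm:KPZ} and Corollary \ref{cor:joint}}\label{sec:KPZ}

Besides the stationarity of $\pi_v$, we use the following results of \cite{BC}.
\begin{itemize}
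\item \cite[Propositions 5.2 and 5.3]{BC}: $Z$ is jointly continuous, is given by its chaos series, and satisfies the composition law at fixed arguments. For positive initial data with $\EE e^{2f(x)}\le Ce^{Cx}$, the mild solution is continuous and positive, and is given by \eqref{eq:solution}.
\item \cite[Theorem 5.4(1)]{BC}: $Z$ is the limit in law, locally uniformly, of rescaled partition functions of reflected simple random walks on the even sublattice, with nonnegative vertex weights.
\item \cite[Lemma 4.3]{BC}: for $v\le0$, $\HH_{-v,v}$ is a standard Brownian motion with drift $-v$.
\end{itemize}

\subsection{The kernel}
The Robin heat kernel is symmetric. So the chaos series shows that
\begin{equation}\label{eq:reverse}
\tilde Z(s,x;t,y):=Z(-t,y;-s,x)
\end{equation}
is the Green's function for the time-reversed noise.

\begin{lemma}\label{lem:KPZkernel}
The Green's function satisfies \textup{(A1)}.
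\end{lemma}

\begin{proof}
The discrete partition functions are nonnegative, and they satisfy \eqref{eq:TP} by exchanging tails. Both properties pass to the limit.

We next show that $Z(s,x;t,y)>0$ almost surely for fixed arguments. We use the zero--one argument from multiplicative chaos \cite{Kah}; see \cite{QRV} for this representation of the stochastic heat equation. Let $\mathsf P$ be the finite measure on paths $\omega$ from $(s,x)$ to $(t,y)$ whose finite-dimensional densities are products of Robin heat kernels. It is a reflected Brownian bridge weighted by an exponential of its local time at $0$. Let $(e_i)$ be an orthonormal basis of $L^2([s,t]\times\R_{\ge0})$ consisting of bounded functions. Put $\xi_i=\xi(e_i)$ and $\omega_i=\int_s^te_i(r,\omega(r))dr$. Comparing chaos expansions gives
\[
\EE\big[Z(s,x;t,y)\,\big|\,\xi_1,\dots,\xi_n\big]=\int\mathsf P(d\omega)\prod_{i=1}^ne^{\omega_i\xi_i-\omega_i^2/2},
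\]
and this martingale converges almost surely to $Z(s,x;t,y)$. Each factor is bounded above and below by positive random constants, uniformly in $\omega$. So positivity of the limit is a tail event for the independent variables $\xi_i$. Since $\EE Z>0$, it has probability one.

Now fix $s<t$ and $y_1$. By \eqref{eq:TP}, for all $x$ and all $y\le y_1$,
\[
Z(s,x;t,y)\le Z(s,x;t,y_1)\,\frac{Z(s,0;t,y)}{Z(s,0;t,y_1)},
\]
and there is a symmetric bound in the starting point. By dominated convergence, the integrals in the composition law and in \eqref{eq:solution} are continuous in their spatial arguments. So, at fixed times, these formulas hold for all spatial arguments simultaneously.

Finally, take $s<r<r'<t$. The solution with flat initial data is positive, so $Z(r',\cdot\,;t,y)$ is not identically zero for any $y$. By \eqref{eq:reverse}, $Z(s,x;r,\cdot)$ is not identically zero for any $x$. These functions are continuous, and $Z(r,w;r',w')>0$ for almost every $(w,w')$ by Fubini's theorem. Composing at times $r$ and $r'$ gives $Z(s,x;t,y)>0$ for all $x,y$.
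\end{proof}

\subsection{Growth of the stationary solutions}
Put $\sigma_v=-v$ for $v<v_c$, and $\sigma_{v_c}=v_c$. We write $\osc_If=\sup_If-\inf_If$.

\begin{lemma}\label{lem:H}
Fix $v\le v_c$ and let $H=\HH_{u,v}$.
\begin{enumerate}
\item[(a)] For each $\eps>0$, $\sup_x(|H(x)-\sigma_vx|-\eps x)$ is integrable.
\item[(b)] For $p\ge1$, uniformly in $x\ge0$ and $\delta\le1$, we have $\EE\exp(p\osc_{[x,x+1]}H)\le C_p$ and $\|\osc_{[x,x+\delta]}H\|_p\le C_p\delta^{1/2}$.
\item[(c)] $H$ can be coupled with a standard Brownian motion $B^\sigma$ of drift $\sigma_v$ so that $\osc_{[k,k+1]}(H-B^\sigma)\to0$ in probability as $k\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $v=u$, then $H=B_2$ and all three claims are clear. So assume $v<u$, in which case $\zeta>0$ and $\sigma_v=|v|$.

Let $\beta(x)=\sup_{s\le x}\big(|B_1(s)+vs|+|B_2(s)-vs|\big)$. By \eqref{eq:Huv}, $H(x)$ is within $2\beta(x)$ of
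\begin{equation}\label{eq:mainterm}
\log\Big(e^{-|v|x}+\zeta\int_0^xe^{|v|(2s-x)}ds\Big)=|v|x+O\big(1+|\log\zeta|+\log(1+x)\big).
\end{equation}
This gives (a).

Write $W=B_1-B_2$, $J(x)=\int_0^xe^{W(s)}ds$ and $A=\log(1+\zeta J)$, so that $H=B_2+A$. Then
\[
0\le A'(x)\le\min\Big\{\zeta e^{W(x)},\ \frac{e^{W(x)}}{J(x)}\Big\},\qquad e^{A(x+1)-A(x)}\le1+A'(x)\,e^{\osc_{[x,x+1]}W}.
\]
Use the first term of the minimum for $x\le1$ and the second for $x\ge1$. This gives $A'(x)\le(1+\zeta)\exp(\osc_{[(x-1)^+,x]}W)$, and (b) follows.

For (c), suppose first that $v=0$. Then $J(k)e^{-W(k)}$ has the law of $J(k)$, which tends to infinity. So $A'(k)\to0$ in probability, and we take $B^\sigma=B_2$. If $v<0$, take $B^\sigma=B_2+\log(1+\zeta'J)$ with an independent $\zeta'\sim\Gam(-2v)$. This is a copy of $\HH_{-v,v}$, hence a Brownian motion with drift $-v$. Since $J(x)\to\infty$, we have $H(x)-B^\sigma(x)\to\log(\zeta/\zeta')$ almost surely.
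\end{proof}

\begin{proposition}\label{prop:KPZgrowth}
There is a constant $\Lambda_*$ such that, for all $v\le v_c$, the eternal solution with law $\pi_v$ satisfies
\[
h(t,x)=\big(\Lambda_*+\tfrac12v^2\big)t+\sigma_vx+o(|t|+x).
\]
\end{proposition}

\begin{proof}
Write $\langle\cdot,\cdot\rangle$ for the inner product of $L^2(\R_{\ge0})$. For nonzero $\phi\ge0$ in $C_c^\infty((0,\infty))$, define
\[
Y_\phi(t)=\log\langle e^{h(t,\cdot)},\phi\rangle,\qquad Q_\phi(f)=\frac{\langle e^{2f},\phi^2\rangle}{\langle e^f,\phi\rangle^2},\qquad\Psi_\phi(f)=\frac{\langle e^f,\phi''\rangle}{2\langle e^f,\phi\rangle}-\frac12Q_\phi(f).
\]
Mild solutions are weak solutions \cite{Wal}. So It\^o's formula gives, for $t\ge0$,
\begin{equation}\label{eq:ito}
dY_\phi(t)=\Psi_\phi(h(t,\cdot))\,dt+dM_\phi(t),
\end{equation}
where $M_\phi$ is a continuous local martingale with quadratic variation $\int_0^tQ_\phi(h(r,\cdot))\,dr$. Both $\Psi_\phi(f)$ and $Q_\phi(f)$ are unchanged when a constant is added to $f$. Both are bounded by $C_\phi e^{\osc f}$, with the oscillation taken over the support of $\phi$. By Lemma \ref{lem:H}(b), the integrands in \eqref{eq:ito} are thus stationary in time, with finite moments of all orders.

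Fix a smooth probability density $\chi$, supported in $(0,1)$ and symmetric about $\frac12$.

\emph{Step 1: regularity.}
Take $\phi=\delta^{-1}\chi((\cdot-x)/\delta)$ with $\delta\le1$. Then $|Y_\phi(t)-h(t,x)|\le\osc_{[x,x+\delta]}h(t,\cdot)$, while $|\Psi_\phi(f)|\le C\delta^{-2}e^{\osc f}$ and $Q_\phi(f)\le C\delta^{-1}e^{\osc f}$. By \eqref{eq:ito}, Lemma \ref{lem:H}(b) and the Burkholder--Davis--Gundy inequality,
\[
\|h(t,x)-h(s,x)\|_p\le C_p\big(\delta^{1/2}+|t-s|\delta^{-2}+|t-s|^{1/2}\delta^{-1/2}\big).
\]
For $|t-s|\le1$, the choice $\delta=|t-s|^{2/5}$ gives the bound $C_p|t-s|^{1/5}$, uniformly in $x$. By stationarity this holds at negative times too. Together with Lemma \ref{lem:H}(b) and Kolmogorov's continuity criterion, it shows that the oscillation of $h$ on $[n,n+1]\times[k,k+1]$ has all moments bounded, uniformly in $n$ and $k$. By Borel--Cantelli, this oscillation is $o(|n|+k)$. It is therefore enough to prove the proposition for integer $t$.

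For integer $t$, Lemma \ref{lem:H}(a) and Borel--Cantelli give $\bar h(t,x)=\sigma_vx+o(|t|+x)$, exactly as in Lemma \ref{lem:LGgrowth}. Moreover $h(n+1,0)-h(n,0)$ is stationary and integrable. By Birkhoff's theorem, $h(n,0)/n$ has the same almost sure limit as $n\to\infty$ and as $n\to-\infty$. It remains to identify this limit.

\emph{Step 2: the growth rate.}
Let $B$ be a standard Brownian motion without drift, and define $\Lambda_*=\EE\Psi_\chi(B)$. Put $\Lambda=\Lambda_*+v^2/2$ and $\phi_k(x)=e^{-\sigma_v(x-k)}\chi(x-k)$ for $k\in\Z_{\ge0}$. The variables $\Psi_{\phi_k}(B^\sigma)$ are independent and identically distributed. Expanding $\phi_k''$, we find that their mean is
\[
\EE\Psi_\chi(B)+\frac{\sigma_v^2}2-\sigma_v\,\EE\frac{\langle e^B,\chi'\rangle}{\langle e^B,\chi\rangle}=\Lambda.
\]
Here the last expectation vanishes because $\chi'$ is antisymmetric about $\frac12$, and $B(1-\cdot)-B(1)$ has the law of $B$ on $[0,1]$.

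With oscillations taken over $[k,k+1]$,
\[
|\Psi_{\phi_k}(H)-\Psi_{\phi_k}(B^\sigma)|\le Ce^{\osc B^\sigma}\big(e^{2\osc(H-B^\sigma)}-1\big).
\]
By Lemma \ref{lem:H}(b) and (c), this tends to $0$ in $L^1$. Therefore $\overline\Psi_m:=\frac1m\sum_{k<m}\Psi_{\phi_k}$ satisfies $\overline\Psi_m(H)\to\Lambda$ in $L^1$ as $m\to\infty$.

For fixed $k$, the difference $Y_{\phi_k}(t)-h(t,0)$ is bounded in $L^1$, and $\|M_{\phi_k}(t)\|_2=O(\sqrt t)$. Averaging \eqref{eq:ito} over $k<m$ gives
\[
\limsup_{t\to\infty}\Big\|\frac{h(t,0)}t-\Lambda\Big\|_1\le\limsup_{t\to\infty}\frac1t\int_0^t\big\|\overline\Psi_m(h(r,\cdot))-\Lambda\big\|_1\,dr=\big\|\overline\Psi_m(H)-\Lambda\big\|_1.
\]
Letting $m\to\infty$ shows that the limit in Step 1 equals $\Lambda$.
\end{proof}

\subsection{Matching with Section \ref{sec:general}}
Apply \eqref{eq:gauge} with $\lambda_c=\Lambda_*+v_c^2/2$ and $\theta_c=-v_c$, and put $\kappa=v_c-v$. The two notions of regularity then coincide. Proposition \ref{prop:KPZgrowth} gives the expansions in (A2), with
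\[
\lambda(\kappa)=\tfrac12\kappa^2+|v_c|\kappa,\qquad\sigma=2v_c\le0.
\]
Weak continuity of $\pi_v$ on $(-\infty,v_c]$ is clear from \eqref{eq:Huv}. Restricting the integral in \eqref{eq:mainterm} to $[\frac34,1]$ gives
\[
\HH_{u,v}(1)\ge\log(\zeta/4)+|v|/2-2\beta(1),
\]
which tends to infinity in probability as $v\to-\infty$. Thus (A2) holds.

For (A3), note that before normalization $G_T(x)=\tilde Z(0,0;T,x)$, with $\tilde Z$ as in \eqref{eq:reverse}. Let $\tilde h$ be the solution for the reversed noise, started at time $0$ from an independent copy of $\HH_{u,v_c}$. By \eqref{eq:TP}, the function $x\mapsto G_T(x)e^{-\tilde h(T,x)}$ is nonincreasing. At $T=1$ it is therefore bounded by $K=G_1(0)e^{-\tilde h(1,0)}$. By the composition law, it is bounded by the same $K$ for all $T\ge1$. Proposition \ref{prop:KPZgrowth} gives
\[
\tilde h(T,x)=\lambda_cT-\theta_cx+o(T+x).
\]
So the normalized function $e^{-\lambda_cT+\theta_cx}G_T(x)$ is $e^{o(T+x)}$ times a bounded nonincreasing function of $x$. This is (A3).

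Theorem \ref{thm:KPZ} and Corollary \ref{cor:joint} now follow from Theorem \ref{thm:general}, with $b_v(y)=h_\kappa(0,y)+\theta_cy$. \qed

\end{document}
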